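\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Joint moments of Hecke--Maass forms up to degree six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume the generalized Lindel\"of Hypothesis. We prove the conjecture of Hua, Huang and Li on joint moments of Hecke--Maass cusp forms in total degree at most six, with a power saving, when the spectral parameters are separated by an arbitrarily small power and the form of largest eigenvalue occurs at most four times. This includes $f^2g^2h^2$, $f^4g^2$, $f^2g^4$ and $f^3g^3$. Under the same hypothesis we prove the Iwaniec--Sarnak conjecture on $L^p$-norms for every form and every $p\leq 6$.
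\end{abstract}

\maketitle

\section{Introduction}

According to Berry's random wave model \cite{Berry}, eigenfunctions of large eigenvalue on a chaotic surface should take Gaussian values. Arithmetic surfaces allow one to test this with $L$-functions. Let $\HH$ be the upper half plane, with measure $\mathrm d\mu=\mathrm dx\,\mathrm dy/y^2$ and Laplacian $\Delta=-y^2(\partial_x^2+\partial_y^2)$. Let $X=\SL_2(\mathbb Z)\backslash\HH$, and let $\|\cdot\|_p$ be the $L^p$-norm for the probability measure $\nu=\frac3\pi\mu$ on $X$. By a Hecke--Maass form we mean a real valued cusp form $f$ on $X$ which is an eigenfunction of all Hecke operators and satisfies $\Delta f=(\frac14+t_f^2)f$ and $\|f\|_2=1$. The Gaussian moments are $c_n=(n-1)!!$ for even $n$ and $c_n=0$ for odd $n$. Hua, Huang and Li \cite{HHL} proposed that orthogonal forms behave like independent Gaussians.

\begin{conjecture}\label{conj}
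Fix $\psi\in\mathcal C_c^\infty(X)$ and positive integers $a_1,\dots,a_J$. For pairwise orthogonal Hecke--Maass forms $g_1,\dots,g_J$ with $\min_j t_{g_j}\to\infty$,
\[
 \int_X\psi\prod_{j=1}^J g_j^{a_j}\dd\nu=\prod_{j=1}^Jc_{a_j}\int_X\psi\dd\nu+o(1).
\]
\end{conjecture}

For $J=1$ this is the Gaussian moments conjecture. The exponent $2$ is quantum unique ergodicity, due to Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound}. The exponent $3$ is due to Huang \cite{Huang}, following Watson \cite{Watson}. For the exponent $4$, Buttcane and Khan \cite{BK} treated $\psi=1$ under the generalized Lindel\"of Hypothesis (GLH), Ki \cite{Ki} proved $\|f\|_4\ll t_f^\eps$, and Zhu \cite{Zhu} recently obtained the asymptotic formula unconditionally.

For $J=2$, the exponents $(2,1)$ were settled in \cite{HHL} under GLH, and the exponents $(2,2)$ with $\psi=1$ under the Riemann and Ramanujan hypotheses. See \cite{Guo} for other mixed fourth moments and \cite{GL} for the $L^6$-norm of holomorphic forms.

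All of these asymptotic formulas have total degree at most four. There one application of Parseval's identity leads to triple products, and hence to $L$-functions. This reduction is not available in higher degree. Our main result reaches degree six.

\begin{theorem}\label{thm:joint}
Assume GLH. Fix $\psi\in\mathcal C_c^\infty(X)$, $0<\delta<1$, and positive integers $a_1,\dots,a_J$ with $a_1\leq4$ and $a_1+\dots+a_J\leq 6$. Let $g_1,\dots,g_J$ be Hecke--Maass forms with $t_{g_{j+1}}\leq t_{g_j}^{1-\delta}$ for $1\le j<J$. Then
\[
 \int_X\psi\prod_{j=1}^J g_j^{a_j}\dd\nu=\prod_{j=1}^Jc_{a_j}\int_X\psi\dd\nu+O_{\psi,\delta}\big(t_{g_J}^{-\delta/2500}\big).
\]
\end{theorem}

\begin{remark}
The only exponent vectors of total degree at most six that are left out are $(5)$, $(6)$ and $(5,1)$. We do not prove the conjecture for these, and we do not remove the separation of the spectral parameters.
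\end{remark}

Theorem \ref{thm:joint} comes from the following statement, in which only the largest spectral parameter has to be separated from the others.

\begin{theorem}\label{thm:dec}
Assume GLH. Fix $\psi\in\mathcal C_c^\infty(X)$ and $0<\delta<1$. Let $1\leq a\leq4$ and $0\leq b\leq 6-a$. Let $f,g_1,\dots,g_b$ be Hecke--Maass forms with $t_{g_i}\leq t_f^{1-\delta}$ for all $i$, where the $g_i$ need not be distinct. Then
\[
 \int_X\psi f^ag_1\cdots g_b\dd\nu=c_a\int_X\psi g_1\cdots g_b\dd\nu+O_{\psi,\delta}\big(t_f^{-\delta/2500}\big).
\]
\end{theorem}

The proof requires an essentially sharp bound for the sixth moment. The conjecture of Iwaniec and Sarnak \cite{IS} predicts that all $L^p$-norms of $f$ on compact sets are $O(t_f^\eps)$. Their bound $\|f\|_\infty\ll t_f^{5/12+\eps}$ and Ki's theorem give $\|f\|_6\ll t_f^{5/36+\eps}$; see \cite{HH} for compact surfaces. Under GLH, Young's equidistribution theorem \cite{Young} and Sogge's local estimates \cite{Sogge2} lower the exponent to $1/9$ on compact sets. We lower it to zero.

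\begin{theorem}\label{thm:six}
Assume GLH. For every Hecke--Maass form $f$ we have $\|f\|_6\ll_\eps t_f^\eps$.
\end{theorem}

We now describe the proofs, writing $t=t_f$. Under GLH the average of $f^2$ over a disc of radius $r$ has variance $O(t^\eps/(tr))$; variances of this kind were studied by Humphries \cite{Humphries}. So about $1/(tr^3)$ discs of radius $r$ can carry too much mass. On a disc that carries the right mass, the integral of $f^6$ is $O(tr^3)$, by the local form of Sogge's estimate \cite{HR,Sogge2}. The two quantities cancel at every scale, and a stopping time argument gives Theorem \ref{thm:six}. This is in the spirit of the high-low method of \cite{GMW}.

Degree six is critical for this argument. A peak of height $t^{1/3}$ on a disc of radius $1/t$ is compatible with the variance bound, and contributes a constant to the sixth moment. Thus Theorem \ref{thm:dec} cannot be reached by interpolation. We must show that the large values of $f$ are too scattered to be seen by functions of lower frequency. For this we use an algebraic version of the broad-narrow decomposition of Bourgain and Guth \cite{BG}. Large values made by waves in several directions are controlled by a bilinear estimate. Large values made by a beam in one direction are controlled by a variance bound for the distribution of directions. That bound follows from an exact recursion between the squares of the raised forms of $f$, which is related to the invariance of microlocal lifts under the geodesic flow \cite{Zelditch,AZ}.

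\medskip
\textbf{Structure of this paper.}
In \S\ref{sec:main} we deduce Theorems \ref{thm:joint} and \ref{thm:dec} from Theorem \ref{thm:six} and two propositions. The input from $L$-functions is in \S\ref{sec:spec}. Theorem \ref{thm:six} is proved in \S\ref{sec:six}, and the two propositions in \S\ref{sec:large} and \S\ref{sec:small}.

We assume GLH from now on. It is used for $\zeta(s)$, $L(s,\sym^2f)$, $L(s,h)$ and $L(s,\sym^2f\times h)$, where $h$ is a Maass or holomorphic Hecke cusp form of level one. We write $t=t_f$ and $\lambda=\frac14+t^2$, and we may suppose that $t$ is large. The value of $\eps>0$ may change from line to line.

\section{Proof of Theorems \ref{thm:joint} and \ref{thm:dec}}\label{sec:main}

Given $z\in\HH$, the coordinate $\zeta=(w-z)/(w-\bar z)$ identifies $\HH$ with the unit disc. We measure distance by $|\zeta|=\tanh(d(z,w)/2)$, which is a metric, and we put $B(z,r)=\{|\zeta|<r\}$. Norms on such discs are taken in $\HH$ with respect to $\mu$. Fix a smooth $\phi\geq0$ which is $1$ on $[0,3]$ and vanishes on $[4,\infty)$. For $r\leq1/20$ let $\phi_r$ be the multiple of $\phi(|\zeta|/r)$ with integral one, and put
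\[
 A_rF(z)=\int_{\HH}\phi_r F\dd\mu .
\]
These are point-pair invariant operators. They are self-adjoint, commute with each other, and are contractions on every $L^q(X)$. Integration along geodesics gives
\begin{equation}\label{eq:poincare}
 \|F-A_rF\|_q\ll r\|\nabla F\|_q .
\end{equation}

The first proposition evaluates the first four moments of $f$ on most small discs. The second controls the large values.

\begin{proposition}\label{prop:small}
For $2\leq a\leq4$ and $2\leq R\leq t^{1/2}$ we have
\[
 \|A_{R/t}(f^a)-c_a\|_1\ll t^\eps R^{-1/10}.
\]
\end{proposition}

\begin{proposition}\label{prop:large}
Fix a compact set $\mathcal C\subset X$. Let $2\leq K\leq t^{1/100}$ be an integer and $\rho=K^{15}/t$. There is a measurable set $\mathcal E\subset\mathcal C$ such that $A_\rho(f^4)\ll K^{10}$ on $\mathcal C\setminus\mathcal E$, and
\[
 \int_{\mathcal E}\big(1+A_\rho(f^4)\big)^{3/2}\dd\nu\ll t^\eps K^{-1/2}.
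\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
Put $\Theta=\psi g_1\cdots g_b$, $p=6/a$ and $q=6/(6-a)$. Interior elliptic estimates on discs of radius $\asymp1/t_g$ give $\|\nabla g\|_6\ll t_g\|g\|_6$ for any Hecke--Maass form $g$. By Theorem \ref{thm:six} and H\"older's inequality,
\[
 \|\Theta\|_q\ll t^\eps,\qquad \|\nabla\Theta\|_q\ll t^{1-\delta+\eps},\qquad \|f^a\|_p\ll t^\eps .
\]
If $a=1$, then $\int\Theta f\dd\nu=\lambda^{-1}\int\nabla\Theta\cdot\nabla f\dd\nu\ll t^{-\delta+\eps}$. So let $a\geq2$, and hence $p\leq3$. Put
\[
 K=\lfloor t^{\delta/410}\rfloor,\quad R=K^{205},\quad \rho=K^{15}/t,\quad \Phi=A_\rho(f^a-c_a),\quad\Psi=A_{R/t}\Phi .
\]
Two applications of \eqref{eq:poincare} give
\begin{equation}\label{eq:smooth}
 \int_X\Theta\,(f^a-c_a)\dd\nu=\int_X\Theta\Psi\dd\nu+O(Rt^{-\delta+\eps}).
\end{equation}
Apply Proposition \ref{prop:large} to a fixed compact neighborhood $\mathcal C$ of $\operatorname{supp}\psi$. Since $|\Phi|\ll(1+A_\rho(f^4))^{a/4}$, we have $\|\Phi1_{\mathcal E}\|_p^p\ll t^\eps K^{-1/2}$, and
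\[
 |\Psi|\leq CK^{10}+A_{R/t}(|\Phi|1_{\mathcal E})\qquad\text{on }\operatorname{supp}\psi
\]
for some constant $C$. At points of $\operatorname{supp}\psi$ with $|\Psi|>2CK^{10}$ we get $|\Psi|\leq2A_{R/t}(|\Phi|1_{\mathcal E})$. At the other points $|\Psi|^p\ll K^{20}|\Psi|$. Also $\|\Psi\|_1\ll t^\eps R^{-1/10}$ by Proposition \ref{prop:small}, because $A_\rho$ and $A_{R/t}$ commute. Therefore
\[
 \int_{\operatorname{supp}\psi}|\Psi|^p\dd\nu\ll t^\eps\big(K^{-1/2}+K^{20}R^{-1/10}\big)\ll t^\eps K^{-1/2}.
\]
So \eqref{eq:smooth} is $O(t^\eps K^{-1/6}+t^{-\delta/2+\eps})=O(t^{-\delta/2500})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joint}]
Apply Theorem \ref{thm:dec} with $f=g_1$ and $a=a_1$. If $a_1=1$ we are done, as $c_1=0$. Otherwise all $a_j$ are at most $4$, and we apply it to $g_2,\dots,g_J$ in turn.
\end{proof}

\section{The squares of the raised forms}\label{sec:spec}

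\subsection{Raising and lowering operators}
We say that $F$ has weight $n\in\mathbb Z$ if $F(\gamma z)=\big(\frac{cz+d}{|cz+d|}\big)^{2n}F(z)$ for $\gamma\in\SL_2(\mathbb Z)$, so that the classical weight is $2n$. The Maass operators $E^+=2iy\partial_z+n$ and $E^-=-2iy\partial_{\bar z}-n$ change the weight by $\pm1$. They satisfy the Leibniz rule, they are exchanged by complex conjugation, and the adjoint of $E^+$ is $-E^-$. They commute with the Casimir operator
\[
 \Omega=-E^-E^+-n(n+1)=-E^+E^--n(n-1).
\]
Take the coordinate $\zeta$ centered at any point $z$, and multiply functions of weight $n$ by the $n$th power of a suitable function of modulus one. With $D=1-|\zeta|^2$ and $\partial=\partial_\zeta$, the operators become
\begin{equation}\label{eq:chart}
 E^+=D\partial-n\bar\zeta,\qquad E^-=D\bar\partial+n\zeta,\qquad
 \Omega=\Delta-nD(\zeta\partial-\bar\zeta\bar\partial)-n^2D .
\end{equation}
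We call this the chart at $z$, and we define $A_rF(z)=\int\phi_rF\dd\mu$ in this chart for $F$ of any weight. Then $|F|$ and $|A_rF|$ are functions on $X$.

Put $\alpha_n=\sqrt{\lambda+n(n+1)}$. The raised and lowered forms $f_n$ of weight $n$ are defined by $f_0=f$ and
\begin{equation}\label{eq:ladder}
 E^+f_n=\alpha_nf_{n+1},\qquad E^-f_{n+1}=-\alpha_nf_n .
\end{equation}
We have $\Omega f_n=\lambda f_n$, $\|f_n\|_2=1$ and $\overline{f_n}=(-1)^nf_{-n}$. The same relations define $u_n$ for any solution of $\Delta u=\lambda u$ on $\HH$.

\begin{lemma}\label{lem:chain}
Let $\Delta u=\lambda u$ on $\HH$. If $r\leq1/4$ and $n^2\ll tr$, then
\[
 \|u_n\|_{L^2(B(z,r))}\ll\|u\|_{L^2(B(z,2r))}.
\]
\end{lemma}

\begin{proof}
By conjugation we may take $n\geq0$. Let $0\leq\chi\leq1$ be $1$ on $B(z,r)$ and supported in $B(z,2r)$, with $\nabla\chi\ll1/r$. Put $b_k=\|\chi^ku_k\|_{L^2(B(z,2r))}$. Integration by parts gives
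\[
 \alpha_kb_{k+1}^2=\int\chi^{2k+2}E^+u_k\cdot\overline{u_{k+1}}\dd\mu\leq\alpha_kb_k^2+O\big((k+1)r^{-1}b_kb_{k+1}\big).
\]
So $b_{k+1}\leq(1+O((k+1)/(tr)))b_k$, and $b_n\ll b_0$.
\end{proof}

\subsection{Spectral measures}
Put $F_0=f^2-1$ and $F_m=f_m^2$ for $m\geq1$. Let $\sigma_m$ be the spectral measure of $F_m$ for $\Omega$. The measure $\sigma_0$ lives on the points $x=\frac14+\tau^2$ with $\tau\geq0$.

Let $h$ be a Hecke--Maass form with $t_h=\tau$, or the Eisenstein series $E(\cdot,\frac12+i\tau)$. Watson's formula \cite{Watson} in the first case and unfolding in the second, with Stirling's formula, GLH and the lower bounds at $s=1$ (see \cite{HL}), give
\[
 |\langle f^2,h\rangle|^2\ll\frac{(t+\tau)^\eps e^{-\pi\max(\tau-2t,0)}}{(1+\tau)(2t+\tau)^{1/2}(1+|2t-\tau|)^{1/2}};
\]
see \cite[\S2]{HHL}. There are $O(k+1)$ forms with $k\leq t_h\leq k+1$. Hence
\begin{equation}\label{eq:sigma0}
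 \sigma_0\{k\leq\tau\leq k+1\}\ll\frac{t^\eps e^{-2\max(k-2t,0)}}{t^{1/2}(1+|2t-k|)^{1/2}}\qquad(k\geq0).
\end{equation}

\begin{lemma}\label{lem:dom}
For $0\le m\leq t^{1/2}$ we have $\sigma_m\leq\sigma_0+\sigma_m'$, where $\sigma_m'$ is supported in $[-4m^2,0]$ and has mass $O(m^2t^{-1+\eps})$. In particular $\|f_m\|_4\ll t^\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:ladder} we have the exact identity
\[
 E^+F_m=2\alpha_mf_mf_{m+1}=-E^-F_{m+1}.
\]
Taking spectral measures of both sides gives
\[
 \big(x+2m(2m+1)\big)\dd\sigma_m(x)=\big(x+(2m+1)(2m+2)\big)\dd\sigma_{m+1}(x).
\]
Thus $\sigma_{m+1}\leq\sigma_m$ away from the point $x=-(2m+1)(2m+2)$. The eigenspace at this point is the kernel of $E^-$, which consists of the functions $y^{k/2}h$ with $h$ a holomorphic cusp form of classical weight $k=4m+4$. Its dimension is $O(m+1)$. By induction it suffices to show that
\begin{equation}\label{eq:hol}
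 |\langle f_m^2,y^{2m}h\rangle|^2\ll t^{-1+\eps}
\end{equation}
for $m\leq t^{1/2}$ and each Hecke eigenform $h$ of classical weight $4m\geq12$ with $\|y^{2m}h\|_2=1$.

We use Ichino's formula \cite{Ichino}. It says that the left side of \eqref{eq:hol} is an absolute constant times
\[
 \frac{L(1/2,h)L(1/2,\sym^2f\times h)}{L(1,\sym^2f)^2L(1,\sym^2h)}\,I,
\]
where $I$ is the integral over $\operatorname{PGL}_2(\mathbb R)$ of the product of the diagonal matrix coefficients of the three unit vectors. The quotient of $L$-values is $O(t^\eps)$. The matrix coefficient of $h$ vanishes outside $G=\operatorname{PSL}_2(\mathbb R)$, and on $G$ it has modulus $\cosh(d(i,gi)/2)^{-4m}$. If $\pi$ is the representation generated by $f$, we get
\[
 |I|\leq\int_GW(g)|\langle\pi(g)f_m,f_m\rangle|^2\dd g,\qquad W(g)=\cosh(d(i,gi)/2)^{-12}.
\]
For any vector $v$, the function $u(gi)=\langle\pi(g)f,v\rangle$ satisfies $\Delta u=\lambda u$, and $|u_m(gi)|=|\langle\pi(g)f_m,v\rangle|$. The weight $W$ varies by a bounded factor on discs of radius $1/2$. So Lemma \ref{lem:chain} with $r=1/4$ lets us replace the first $f_m$ by $f$, at the cost of a constant. Since $W(g)=W(g^{-1})$, we may do the same with the second. The spherical function satisfies $\langle\pi(g)f,f\rangle\ll(t\sinh d(i,gi))^{-1/2}$. Hence $I\ll1/t$, which proves \eqref{eq:hol}. The last claim follows from \eqref{eq:sigma0}.
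\end{proof}

\begin{lemma}\label{lem:var}
Let $0\leq m<K$ and $1/t\leq r\leq1/(20K^2)$. There is a function $H_{m,r}$ of weight $2m$ with
\[
 \|H_{m,r}\|_2^2\ll\frac{t^\eps}{tr},\qquad |A_rF_m(z)|^2\ll r^{-2}\int_{B(z,4r)}|H_{m,r}|^2\dd\mu\quad(z\in\HH).
\]
\end{lemma}

\begin{proof}
Take $H_{m,r}=(1+r^2\Omega)^{-1}F_m$, noting that $1+r^2\Omega\geq1/2$ in weight $2m$. By Lemma \ref{lem:dom} and \eqref{eq:sigma0}, its squared norm is $O(t^\eps/(tr)+K^2t^{-1+\eps})$. For the second bound, move $1+r^2\Omega$ onto $\phi_r$ in the chart at $z$. By \eqref{eq:chart} we have $(1+r^2\Omega)\phi_r\ll r^{-2}$, and we apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:six}}\label{sec:six}

\subsection{Two local estimates}
Let $1/t\leq r\leq1/100$. For a smooth function $V$ on $B(z,3r)$ put
\[
 [V]=r^{-1}\|V\|_{L^2(B(z,3r))}+t^{-1}\|(\Delta-\lambda)V\|_{L^2(B(z,3r))}.
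\]
The first estimate below is a form of \cite[(2.6)]{Sogge2}. The second, needed only in \S\ref{sec:large}, follows the classical $L^4$ argument for the circle \cite{Fefferman}.

\begin{lemma}\label{lem:local}
We have
\begin{align}
 \int_{B(z,r)}|V|^6\dd\mu&\ll tr^3[V]^6,\label{eq:L6}\\
 \int_{B(z,r)}|\partial V\bar\partial V'-\bar\partial V\partial V'|^2\dd\mu&\ll t^4r^2(1+tr^3)^4[V]^2[V']^2.\label{eq:jac}
\end{align}
\end{lemma}

\begin{proof}
Let $U=\chi V$, where $\chi$ is a standard cutoff equal to $1$ on $B(z,r)$ and supported in $B(z,2r)$. Caccioppoli's inequality gives $\|\nabla V\|_{L^2(B(z,2r))}\ll tr[V]$. Hence
\begin{equation}\label{eq:quasi}
 \|U\|_{L^2}\ll r[V],\qquad\|(\Delta-\lambda)U\|_{L^2}\ll t[V].
\end{equation}
Embed $B(z,2r)$ isometrically in a fixed compact hyperbolic surface, and let $\Pi_k$ be the spectral projection of $\sqrt\Delta$ to $[k,k+1)$ on that surface. Sogge's theorem \cite{Sogge1} states that $\|\Pi_kU\|_{L^6}\ll(1+k)^{1/6}\|\Pi_kU\|_{L^2}$. By \eqref{eq:quasi} and the Cauchy--Schwarz inequality,
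\[
 \|U\|_{L^6}^2\ll r^2[V]^2\sum_{k\geq0}\ \sup_{k\leq s\leq k+1}\frac{(1+k)^{1/3}}{1+(r/t)^2(s^2-\lambda)^2}\ll t^{1/3}r[V]^2 .
\]
This is \eqref{eq:L6}.

For \eqref{eq:jac} we use the Euclidean Fourier transform in $\zeta$. Since $\Delta=-D^2\partial\bar\partial$ and $D=1+O(r^2)$, \eqref{eq:quasi} gives $\|(\partial\bar\partial+\lambda)U\|_{L^2}\ll t(1+tr^3)[V]$. In polar coordinates write $U=\int_0^\infty U_s\,s\dd s$, where
\[
 U_s(\zeta)=\int_0^{2\pi}\beta_s(\theta)\exp\big(is\operatorname{Re}(\zeta e^{-i\theta})\big)\dd\theta .
\]
By the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{equation}\label{eq:star}
\begin{split}
 \int_0^\infty s^{3/2}\|\beta_s\|_{L^2}\dd s&\ll t(1+tr^3)[V]\Big(\int_0^\infty\frac{s^2\dd s}{(t/r)^2+(s^2-4\lambda)^2}\Big)^{1/2}\\
 &\ll tr^{1/2}(1+tr^3)[V].
\end{split}
\end{equation}
Do the same for $V'$. The map $(\theta,\theta')\mapsto se^{i\theta}+s'e^{i\theta'}$ takes each nonzero value at most twice, and its Jacobian is $ss'|\sin(\theta-\theta')|$. The symbol of $\partial U\bar\partial U'-\bar\partial U\partial U'$ has the same modulus, up to a constant. So Plancherel's theorem gives
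\[
 \|\partial U_s\bar\partial U'_{s'}-\bar\partial U_s\partial U'_{s'}\|_{L^2(\mathbb C)}\ll(ss')^{1/2}\|\beta_s\|_{L^2}\|\beta'_{s'}\|_{L^2}.
\]
Now \eqref{eq:jac} follows from Minkowski's inequality and \eqref{eq:star}.
\end{proof}

\subsection{Regular points}
Let $K\geq1$ be an integer and $1/t\leq r\leq1/(100K^2)$. We call $z$ \emph{$r$-regular} if
\begin{equation}\label{eq:reg}
 A_{4r}(f^2)(z)\leq2\qquad\text{and}\qquad\sum_{1\leq m<K}|A_r(f_m^2)(z)|^2\leq1,
\end{equation}
and \emph{$r$-irregular} otherwise. Put $M(z,r)=r^{-1}\|f\|_{L^2(B(z,8r))}$. The first condition and \eqref{eq:L6} show that
\begin{equation}\label{eq:regL6}
 M(z,r)\ll1,\qquad\int_{B(z,r)}f^6\dd\mu\ll tr^3\qquad\text{if $z$ is $r$-regular.}
\end{equation}

\begin{lemma}\label{lem:irr}
The points of $X$ within distance $r$ of an $r$-irregular point form a set of measure $O(Kt^\eps/(tr))$. If $S\subset X$ is a measurable set of $r$-irregular points and $W\geq0$ is measurable on $X$, then
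\begin{equation}\label{eq:irr}
 \int_SW\dd\nu\ll\frac{Kt^\eps}{tr^3}\,\sup_{z\in S}\int_{B(z,r/2)}W\dd\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal H=|H_{0,4r}|^2+\sum_{1\leq m<K}|H_{m,r}|^2$. By Lemma \ref{lem:var} we have $\|\mathcal H\|_1\ll Kt^\eps/(tr)$, and $r^{-2}\int_{B(w,17r)}\mathcal H\dd\mu\gg1$ whenever $w$ is within $r$ of an irregular point. Markov's inequality gives the first claim. For the second we write
\begin{equation}\label{eq:fubini}
 \int_SW\dd\nu=\int_X\frac1{\mu(B(w,r/4))}\int_{B(w,r/4)}1_SW\dd\mu\dd\nu(w).
\end{equation}
The inner integral vanishes unless $w$ is within $r/4$ of some $z\in S$, and then $B(w,r/4)\subset B(z,r/2)$.
\end{proof}

\subsection{The stopping time argument}
Take $K=1$, and let $r$ run over the powers of two from $r_0\in[1/t,2/t)$ to $r_1=2^{-7}$. Every point of $X$ belongs to one of the following classes.
\begin{itemize}
\item[a)] It is $r_0$-regular.
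\item[b)] It is $r$-irregular and $2r$-regular for some $r_0\leq r<r_1$.
\item[c)] It is $r_1$-irregular.
\end{itemize}
By \eqref{eq:regL6} and the identity \eqref{eq:fubini}, class a) contributes $O(r_0^{-2}\cdot tr_0^3)=O(1)$ to $\int_Xf^6\dd\nu$. By \eqref{eq:regL6} and \eqref{eq:irr}, each of the $O(\log t)$ radii in class b) contributes $O(t^\eps)$.

For class c), write $f=\sqrt y\sum_{n\neq0}\rho_f(n)K_{it}(2\pi|n|y)e^{2\pi inx}$. We have $\sum_{|n|\leq N}|\rho_f(n)|^2\ll t^\eps N\cosh\pi t$ by \cite{HL,Iwaniec}. For $z$ in the standard fundamental domain,
\[
 \int_{B(z,1/4)}f^2\dd\mu\ll\int_{1/2}^\infty\int_0^1f^2\dd x\frac{\mathrm dy}y=\sum_{n\neq0}|\rho_f(n)|^2\int_{1/2}^\infty K_{it}(2\pi|n|y)^2\dd y\ll t^\eps .
\]
Here we used $\int_0^\infty K_{it}(u)^2\dd u=\pi^2/(4\cosh\pi t)$ for $|n|\leq t$, and $K_{it}(u)\ll e^{-u}$ for $|n|>t$. So \eqref{eq:L6} gives $\int_{B(z,r_1)}f^6\dd\mu\ll t^{1+\eps}$ for all $z$, and class c) contributes $O(t^\eps)$ by \eqref{eq:irr}. This proves Theorem \ref{thm:six}. \qed

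\section{Large values}\label{sec:large}

In this section we prove Proposition \ref{prop:large}. Let $K\geq2$.

\subsection{Broad and narrow points}
In any chart put
\[
 v_\theta=\frac1K\sum_{j=0}^{K-1}e^{-ij\theta}f_{2j},\qquad Q_j=f_{2j+2}f_0-f_{2j}f_2,
\]
\[
 \mathcal N=\sup_\theta|v_\theta|,\qquad\mathcal B=\sum_{j=-1}^{K-2}|Q_j|^2 .
\]
A change of chart multiplies $f_n$ by the $n$th power of a function of modulus one. So $\mathcal N$ and $\mathcal B$ are well defined functions on $X$. One should think of $v_\theta$ as the part of $f$ travelling along one direction, to within an angle $1/K$.

\begin{lemma}\label{lem:bn}
We have $f^4\leq16\mathcal N^4+100K^2\mathcal B$ everywhere.
\end{lemma}

\begin{proof}
Put $\eta=1/(10K)$. We may suppose that $f\neq0$ and $|Q_j|\leq\eta f^2$ for $-1\leq j\leq K-2$ at the given point. Since $Q_{-1}=f^2-|f_2|^2$, there is a $\theta$ with $|f_2/f-e^{i\theta}|\leq\eta$. The numbers $y_j=e^{-ij\theta}f_{2j}/f$ then satisfy $y_0=1$ and $|y_{j+1}-y_j|\leq\eta(1+|y_j|)$. By induction $|y_j-1|\leq3j\eta\leq1/2$ for $0\le j<K$. Hence $|v_\theta|\geq|f|/2$.
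\end{proof}

In the next two lemmas we assume $K^2/t\leq r\leq1/(100K^2)$, work in the chart at $z$, and write $M=M(z,r)$. Lemma \ref{lem:chain} gives
\begin{equation}\label{eq:fn}
 \|f_n\|_{L^2(B(z,4r))}\ll rM\qquad(|n|\leq2K+1).
\end{equation}
By \eqref{eq:chart} we have $(\Delta-\lambda)f_n=nD(\zeta\partial-\bar\zeta\bar\partial)f_n+n^2Df_n$, and \eqref{eq:ladder} expresses the derivatives through $f_n$ and $f_{n\pm1}$. Therefore
\begin{equation}\label{eq:fnq}
 t^{-1}\|(\Delta-\lambda)f_n\|_{L^2(B(z,3r))}\ll Kr^2M,\qquad[f_n]\ll M\qquad(|n|\leq2K).
\end{equation}

\begin{lemma}\label{lem:broad}
For every $z$ we have $\int_{B(z,r)}\mathcal B\dd\mu\ll Kr^2(1+tr^3)^4M^4$.
\end{lemma}

\begin{proof}
Let $V=f_{2j+1}$ and $V'=f_1$, and let $P$ be the maximum of $|f_n|$ over $n\in\{0,1,2,2j,2j+1,2j+2\}$. By \eqref{eq:ladder},
\[
 E^+V\,E^-V'-E^-V\,E^+V'=-\lambda Q_j+O(K^2P^2).
\]
On $B(z,r)$ the terms of order zero in $E^\pm$ are $O(Kr)$. So
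\[
 Q_j\ll t^{-2}|\partial V\bar\partial V'-\bar\partial V\partial V'|+Krt^{-1}P^2 .
\]
By \eqref{eq:jac} and \eqref{eq:fnq}, the square of the first term has integral $O(r^2(1+tr^3)^4M^4)$. By \eqref{eq:L6} and H\"older's inequality, $\int_{B(z,r)}P^4\dd\mu\ll r^2(tr)^{2/3}M^4$, so the second term contributes $O(r^2M^4)$. Now sum over $j$.
\end{proof}

\begin{lemma}\label{lem:narrow}
If $z$ is $r$-regular, then $\int_{B(z,r)}\mathcal N^6\dd\mu\ll K^{-3/2}tr^3$.
\end{lemma}

\begin{proof}
Here $M\ll1$. For $|k|,|l|\leq2K$ integrate $E^+(f_kf_l)=\alpha_kf_{k+1}f_l+\alpha_lf_kf_{l+1}$ against $\phi_r$. The left side gives $O(1/r)$, by parts and \eqref{eq:fn}. Since $\alpha_l/\alpha_k=1+O(K^2/t^2)$, we get
\[
 A_r(f_{k+1}f_l)(z)=-A_r(f_kf_{l+1})(z)+O\big(1/(tr)\big).
\]
Put $Y_m=A_r(f_m^2)(z)$. For $0\leq j,k<K$ we apply this relation $j+k$ times, and find
\[
 A_r(f_{2j}\overline{f_{2k}})(z)=A_r(f_{2j}f_{-2k})(z)=(-1)^{j-k}Y_{j-k}+O(1/K).
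\]
With \eqref{eq:fnq} this gives
\[
 [v_\theta]^2\ll\int\phi_r|v_\theta|^2\dd\mu+K^2r^4\ll\frac1{K^2}\Big|\sum_{|m|<K}(K-|m|)(-1)^me^{-im\theta}Y_m\Big|+\frac1K .
\]
We have $Y_0\ll1$ and $|Y_{-m}|=|Y_m|$, so $\sum_{|m|<K}|Y_m|^2\ll1$ by \eqref{eq:reg}. The Cauchy--Schwarz inequality gives $[v_\theta]^2\ll K^{-1/2}$, and Parseval's identity gives $\int_0^{2\pi}[v_\theta]^4\dd\theta\ll K^{-2}$. Hence $\int_0^{2\pi}[v_\theta]^6\dd\theta\ll K^{-5/2}$.

At each point, $v_\theta^3$ is a trigonometric polynomial in $\theta$ with at most $3K$ terms. So $\mathcal N^6\ll K\int_0^{2\pi}|v_\theta|^6\dd\theta$, and the lemma follows from \eqref{eq:L6}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}
Put $r_0=64\rho$, and let $\mathcal E$ be the set of $r_0$-irregular points of $\mathcal C$. On $\mathcal C\setminus\mathcal E$, \eqref{eq:regL6} gives
\[
 A_\rho(f^4)\leq A_\rho(f^6)^{2/3}\ll(t\rho)^{2/3}=K^{10}.
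\]
Also $\nu(\mathcal E)\ll t^\eps K^{-14}$ by Lemma \ref{lem:irr}.

A disc of radius $r$ centered in $\mathcal C$ has measure $\gg r^2$ in $X$. So by Lemma \ref{lem:irr}, $\mathcal C$ contains an $r$-irregular point only if $tr^3\ll Kt^\eps$. It follows that $\mathcal E$ is covered by the sets
\[
 S_r=\{z\in\mathcal C:\ z\text{ is $r/2$-irregular and $r$-regular}\},
\]
where $r=2^kr_0$ with $k\geq1$ and $tr^3\ll Kt^\eps$. There are $O(\log t)$ such radii. Since $K\leq t^{1/100}$, they all lie in $[K^2/t,1/(100K^2)]$, as does $4\rho$, and $t\rho^3\leq1$.

Let $z\in S_r$. For $w\in B(z,r/4)$ we have $B(w,32\rho)\subset B(z,r)$. By Jensen's inequality and Lemma \ref{lem:narrow},
\begin{equation}\label{eq:N}
 \int_{B(z,r/4)}A_\rho(\mathcal N^4)^{3/2}\dd\mu\leq\int_{B(z,r)}\mathcal N^6\dd\mu\ll K^{-3/2}tr^3 .
\end{equation}
For the same $w$, H\"older's inequality and \eqref{eq:regL6} give
\[
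 M(w,4\rho)^2\ll(tr^3/\rho^2)^{1/3}=trK^{-10}.
\]
Lemma \ref{lem:broad} at radius $4\rho$ therefore shows that $(A_\rho\mathcal B(w))^{1/2}\ll K^{1/2}trK^{-10}$. The same lemma at radius $r$ shows that $\int_{B(z,r/4)}A_\rho\mathcal B\dd\mu\ll t^\eps K^5r^2$. Thus
\begin{equation}\label{eq:B}
 \int_{B(z,r/4)}(K^2A_\rho\mathcal B)^{3/2}\dd\mu\ll K^3\cdot K^{-19/2}tr\cdot t^\eps K^5r^2=t^\eps K^{-3/2}tr^3 .
\end{equation}
We insert Lemma \ref{lem:bn}, \eqref{eq:N} and \eqref{eq:B} in \eqref{eq:irr}, applied at radius $r/2$. This gives
\[
 \int_{S_r}A_\rho(f^4)^{3/2}\dd\nu\ll\frac{Kt^\eps}{tr^3}\cdot K^{-3/2}tr^3=t^\eps K^{-1/2}.
\]
Summing over $r$ proves the proposition. \qed

\section{Moments on small discs}\label{sec:small}

It remains to prove Proposition \ref{prop:small}. Put $r=R/t$.

\subsection{The second and third moments}
Integrating the second bound of Lemma \ref{lem:var} over $X$ gives $\|A_r(f^2)-1\|_2\ll t^\eps R^{-1/2}$.

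For the third moment put $s=R^{-2/3}$, and let $P$ be the spectral projection of $f^2$ to $|x-\lambda|\leq s\lambda$. By \eqref{eq:sigma0}, $\|P\|_2\ll t^\eps s^{1/2}$. By the spectral theorem $f^2-P=(\Delta-\lambda)U$, where $t\|U\|_2+\|\nabla U\|_2\ll t^\eps/(st)$. Then
\[
 f^3=fP+\operatorname{div}(U\nabla f-f\nabla U).
\]
Integration by parts gives $\|A_r(f^3)\|_1\ll t^\eps(s^{1/2}+(sR)^{-1})\ll t^\eps R^{-1/3}$.

\subsection{An identity for the fourth power}
Four unit vectors in the plane with sum zero form two opposite pairs. This fact also underlies \cite{Ki,Zhu}. We use it in the following algebraic form. Let $N=\lceil R^{3/10}\rceil$.

\begin{lemma}\label{lem:pair}
If $0\leq m,n<2N$, with $m$ even and $n$ odd, then
\[
 \big\|A_r\big(f^4-3|f_m|^2|f_n|^2\big)\big\|_1\ll t^\eps N^3/R .
\]
\end{lemma}

\begin{proof}
Define a linear map $\mathcal L$ on Laurent polynomials in four variables by
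\[
 \mathcal L(z_1^{n_1}z_2^{n_2}z_3^{n_3}z_4^{n_4})=f_{n_1}f_{n_2}f_{n_3}f_{n_4},
\]
and put $p_k=z_1^k+\dots+z_4^k$. If $Z$ is a monomial with exponents $O(N)$, then $\|\mathcal L(Z)\|_1\ll t^\eps$ by Lemma \ref{lem:dom}. By \eqref{eq:ladder}, $\mathcal L(p_{\pm1}Z)$ differs from $\pm\lambda^{-1/2}E^\pm\mathcal L(Z)$ by $O(N^2t^{-2+\eps})$ in $L^1$. If $Z$ has degree $\mp1$, integration by parts therefore gives
\begin{equation}\label{eq:div}
 \|A_r\mathcal L(p_{\pm1}Z)\|_1\ll t^\eps/R .
\end{equation}

Next we claim that for odd $k$ one can write $p_k=p_1P+p_{-1}P'$, where $P$ and $P'$ are sums of $O(|k|^3)$ monomials of degrees $k-1$ and $k+1$, with bounded coefficients and exponents $O(|k|)$. By inverting the variables we may take $k>0$. We have
\[
 \sum_{k\geq1\text{ odd}}p_kw^k=\sum_{i=1}^4\frac{z_iw}{1-z_i^2w^2}=\frac{\Lambda(w)}{\prod_i(1-z_i^2w^2)},
\]
where the coefficients of the polynomial $\Lambda$ are homogeneous symmetric polynomials of odd degree. They lie in the ideal generated by the elementary symmetric polynomials of odd degree, namely $p_1$ and $z_1z_2z_3z_4p_{-1}$. Expanding the denominator proves the claim.

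Finally, inclusion-exclusion gives
\[
 \sum_{\omega\in S_4}z_{\omega(1)}^mz_{\omega(2)}^{-m}z_{\omega(3)}^nz_{\omega(4)}^{-n}=\sum_{\mathcal P}\prod_{I\in\mathcal P}(-1)^{|I|-1}(|I|-1)!\,p_{s(I)} .
\]
Here $\mathcal P$ runs over the set partitions of the four labelled exponents $m,-m,n,-n$, and $s(I)$ is the sum of the exponents in the block $I$. If $n$ and $-n$ lie in different blocks, the term has a factor $p_k$ with $k$ odd. By the claim and \eqref{eq:div}, its image under $A_r\mathcal L$ has $L^1$-norm $O(t^\eps N^3/R)$. Since $p_0=4$, the other five partitions contribute
\[
 -4p_mp_{-m}+16+2p_mp_{-m}+2p_mp_{-m}-24=-8 .
\]
The image of the left side under $\mathcal L$ is $-24|f_m|^2|f_n|^2$, and $\mathcal L(-8)=-8f^4$. The lemma follows.
\end{proof}

\subsection{The fourth moment}
For $i=0,1$ put $G_i=N^{-1}\sum_{j=0}^{N-1}|f_{2j+i}|^2$.

\begin{lemma}\label{lem:G}
We have $\|G_i-1\|_2\ll t^\eps N^{-1/3}$.
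\end{lemma}

\begin{proof}
Applying $E^-E^+$ to $f_m\overline{f_m}$ gives
\[
 -\Delta|f_m|^2=\alpha_m^2\big(|f_{m+1}|^2-|f_m|^2\big)-\alpha_{m-1}^2\big(|f_m|^2-|f_{m-1}|^2\big).
\]
Since $|f_{-1}|=|f_1|$, it follows that $|f_m|^2-1=q_m(\Delta)F_0$ for polynomials $q_m$ with $q_0=1$, $q_1(x)=1-x/(2\lambda)$ and, for $1\le m\leq 2N$ and $x\ge0$,
\[
 q_{m+1}=2q_1q_m-q_{m-1}+O\Big(\frac{m^2}{t^2}\big((1+x/\lambda)|q_m|+|q_{m-1}|\big)\Big).
\]
Write $q_1(x)=\cos\theta$ and $\beta=|\Im\theta|$, so that $1+x/\lambda\ll e^\beta$. The unperturbed recursion has the solutions $\cos m\theta$ and $\sin m\theta/\sin\theta$, and the latter is at most $me^{(m-1)\beta}$ in modulus. As $N^4=o(t^2)$, variation of constants and induction give
\[
 q_m(x)=\cos m\theta+O(m^4t^{-2}e^{m\beta})\qquad(0\leq m\leq2N).
\]
If $x\leq4\lambda$, then $\beta=0$. If $x=\frac14+\tau^2>4\lambda$, then $\cosh(\beta/2)\leq\tau/(2t)$. So $\beta^2\leq4(\tau-2t)/t$, and $e^{2m\beta}\ll e^{\tau-2t}$ because $m^2\ll t$. In all cases $|q_m(x)|^2\ll e^{\max(\tau-2t,0)}$.

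Put $s=N^{-2/3}$. If $x>4\lambda$ or $|\sin\theta|\leq s$, then $\tau\ll st$ or $\tau\geq2t-O(s^2t)$. By \eqref{eq:sigma0}, this part of the spectrum contributes $O(t^\eps s)$ to $\|G_i-1\|_2^2$. On the rest of the spectrum, summing a geometric series gives
\[
 \frac1N\sum_{j=0}^{N-1}q_{2j+i}(x)\ll\frac1{Ns}+\frac{N^4}{t^2}\ll N^{-1/3}.
\]
Since $\sigma_0$ has mass $O(t^\eps)$, the lemma follows.
\end{proof}

Averaging Lemma \ref{lem:pair} over $m$ and $n$ and using Lemma \ref{lem:G}, we obtain
\[
 \|A_r(f^4)-3\|_1\leq\|A_r(f^4-3G_0G_1)\|_1+3\|G_0G_1-1\|_1\ll t^\eps\Big(\frac{N^3}R+N^{-1/3}\Big).
\]
The right side is $O(t^\eps R^{-1/10})$, and Proposition \ref{prop:small} is proved. \qed

\end{document}
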